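\documentclass[11pt,reqno]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathds{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Piv}{Piv}

\title{\textbf{Logarithmic correlations in the uniform spanning tree and the
Abelian sandpile on the square lattice}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
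We prove that in the stationary Abelian sandpile on $\Z^2$, the covariance of
the events that two sites at distance $r$ have given non-minimal heights is
asymptotic to an explicit multiple of $r^{-4}\log^2 r$. The same law holds for
the number of neighbours of a vertex that lie in its past in the uniform
spanning tree. This confirms a prediction of Jeng, Piroux and Ruelle (2006).
With earlier calculations involving the minimal height, it gives the leading
asymptotics of every two-point height correlation.
\end{abstract}

\section{Introduction}

The \textbf{uniform spanning tree} (UST) of $\Z^2$ is the weak limit of
uniformly chosen spanning trees of large boxes. It is almost surely one-ended
\cite{Pem,BLPS}, so each vertex $v$ is the start of a unique infinite simple
path $\gamma_v$ in the tree, its \textbf{ray}. The second vertex of $\gamma_v$
is the \textbf{parent} $p(v)$, and the edge from $v$ to $p(v)$ is the
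\textbf{arrow} at $v$. The \textbf{past} of $v$ is the finite set of vertices
whose rays contain $v$. Van Engelenburg and Hutchcroft \cite{vEH} proved that
this description is valid on every one-ended recurrent unimodular random graph.

One-endedness says that whether a vertex lies in the past of another is decided
in some finite, random neighbourhood. Much of the interest in this property
comes from the \textbf{Abelian sandpile} \cite{BTW,Dhar}, whose local statistics
are functions of exactly this relation. The stationary state of the sandpile on
a finite box is the uniform measure on the recurrent height configurations. By
one-endedness, these measures converge to a measure $\nu$ on configurations
$h:\Z^2\to\{1,2,3,4\}$ \cite{AJ,JW}. Avalanches were recently shown to be
$\nu$-almost surely finite \cite{BR}. Let $n(v)$ be the number of neighbours of
$v$ that are \emph{not} in its past. Priezzhev \cite{Pri} showed that
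\begin{equation}\label{eq:f}
P_i:=\nu(h(0)=i)=\E f_i(0),\qquad\text{where}\quad
f_i(v)=\frac{\id(n(v)\ge 5-i)}{n(v)}.
\end{equation}
We are concerned with the \textbf{two-point functions}
\[
\sigma_{ij}(x)=\nu\bigl(h(0)=i,\ h(x)=j\bigr)-P_iP_j.
\]

The height $1$ is special because $f_1(v)$ only records whether $v$ is a leaf.
Majumdar and Dhar \cite{MD91} computed that $P_1=2(\pi-2)/\pi^3$ and
\begin{equation}\label{eq:11}
\sigma_{11}(x)=-\frac{P_1^2}{2|x|^4}+O(|x|^{-6}),
\end{equation}
and the field of height-one sites is now well understood \cite{Dur,CCRR}. The
other heights are not local functions of the tree, since the ray of a neighbour
of $v$ can travel far before reaching $v$. Piroux and Ruelle \cite{PiR} and
Jeng, Piroux and Ruelle \cite{JPR} found logarithms in their one-point functions
on the half-plane. They proposed that these heights are logarithmic partners of
the height-one field in a conformal field theory of central charge $-2$. This
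predicts one logarithm in $\sigma_{1j}$ and two in $\sigma_{ij}$ when
$i,j\ge2$, with coefficients determined by
\[
A_2=\frac{2(\pi-2)}{\pi^3},\qquad A_3=\frac{8-\pi}{\pi^3},\qquad
A_4=-\frac{\pi+4}{\pi^3}.
\]
The first prediction was verified by an exact lattice calculation of Poghosyan,
Grigorev, Priezzhev and Ruelle \cite{PGPR}. Poncelet and Ruelle \cite{PoR}
rederived and refined their result, for an arbitrary direction of $x$, using the
grove formulae of Kenyon and Wilson \cite{KW}. We will use it in the form
\begin{equation}\label{eq:1j}
\sigma_{1j}(x)=-\frac{P_1A_j\log|x|}{2|x|^4}+O(|x|^{-4})
\qquad\text{as $x\to\infty$ in $\Z^2$, for $j\in\{2,3,4\}$.}
\end{equation}
These calculations treat the site of height $1$ as a local modification of the
graph, and do not accommodate a second non-local site. To our knowledge even the
exponent $4$ had not been established for $i,j\ge2$, although it is well
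supported numerically \cite{Liu}. We prove the second prediction.

\begin{theorem}\label{T:main}
For every $i,j\in\{2,3,4\}$ we have, as $x\to\infty$ in $\Z^2$, that
\[
\sigma_{ij}(x)=-\frac{A_iA_j\log^2|x|}{2|x|^4}
+O\left(\frac{\log|x|}{|x|^4}\right).
\]
The same estimate holds for the covariance of $f_i(0)$ and $f_j(x)$ in the
uniform spanning tree.
\end{theorem}

Since $\sum_{i\ge2} iA_i=-3/\pi^2$ and $\sum_i if_i=(9-n)/2$, it follows that
\[
\Cov(h(0),h(x))\sim-\frac{9\log^2|x|}{2\pi^4|x|^4}
\qquad\text{and}\qquad
\Cov(n(0),n(x))\sim-\frac{18\log^2|x|}{\pi^4|x|^4}.
\]
The error in Theorem~\ref{T:main} has the predicted order of the next term. We
do not identify the coefficient of that term, and we do not treat three or more
sites.

\medskip
\textbf{About the proof.}
We split $f_i(0)$ into dyadic pieces according to how far the rays of the
neighbours of $0$ travel before reaching $0$. In Section~\ref{sec:local} we use
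the potential kernel to show that a symmetric local function of the arrows is
described at long range by a single number, its \emph{amplitude}. This is a
uniform version, for the oriented tree, of an expansion used for local graph
modifications in \cite{MR}. The estimates of Section~\ref{sec:arms} show that
each dyadic piece has bounded amplitude. The two logarithms come from summing
these amplitudes over the scales below $|x|$ at each of the two sites.

The difficulty is the remaining piece, in which a ray travels a distance of
order $|x|$ and may pass through the other site. In Section~\ref{sec:proof} we
control it by a martingale argument. We show that, for the purpose of
correlating with this remainder, each dyadic piece at $x$ can be replaced by a
smooth average of the degrees in the tree. The degree can in turn be replaced by
$f_1$, so that \eqref{eq:1j} applies. Thus \eqref{eq:1j} is needed both to bound
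the remainder and to identify the constants. No conformal field theory is used.

\section{Local observables of the oriented tree}\label{sec:local}

\subsection{Conventions}

We write $c,C$ for positive absolute constants and $\lesssim$ for an inequality
up to such a constant. Let $B_s(y)$ be the box of $\ell^\infty$ radius $s$ about
$y$, let $\partial B_s(y)$ be its outermost layer, and let $B_s=B_s(0)$. Radii
are rounded to integers. Let $P$ be the transition matrix of simple random walk
and $\mathbf P_z$ its law. The \textbf{potential kernel} $a$ satisfies
$(P-I)a=\id_0$ and $a(x)=\frac2\pi\log|x|+O(1)$ for $x\neq0$. We also write $a$
for the matrix $a(z-w)$. With $\nabla_i$ denoting symmetric difference
quotients, we have
\begin{equation}\label{eq:hess}
\sum_{i,j=1}^2(\nabla_i\nabla_ja(x))^2=\frac8{\pi^2|x|^4}+O(|x|^{-5}).
\end{equation}
We use the Harnack inequality and the difference estimates for harmonic
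functions without comment; see \cite{LL} for all these facts.

We need two properties of the tree. First, given finitely many rays, the rest of
the tree can be sampled by Wilson's algorithm with ordinary random walks; see
\cite{Wil,BLPS} and \cite[Section 2.5]{vEH}. Second, for finite $D$ let $\cF_D$
be generated by the arrows at vertices \emph{outside} $D$. Given $\cF_D$, the
arrows in $D$ are uniform among the choices that create no cycle. This is
immediate in a wired box, and passes to the limit because the past of $D$ is
finite. In particular, changing the parent of $z$ to a given neighbour outside
its past preserves the measure, as in the cycle-breaking dynamics of
\cite{Hut}. We call this operation \textbf{redirecting} $z$.

An \textbf{observable of radius} $\rho\ge4$ is a function $X$ of the arrows in
$B_\rho$. We write $X(y)$ for its translate to $y$ and put
\[
[X]=\rho^2\,\E|X|.
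\]
We call $X$ \textbf{symmetric} if it is invariant under the eight symmetries of
the square. Both $f_1$ and the degree $\deg$ of the origin in the tree are
symmetric observables of radius $4$.

\subsection{Determinants and the potential kernel}

Let $\alpha$ be a choice of arrows on a finite set $B$. Let $P_\alpha$ be the
chain that follows $\alpha$ on $B$ and performs simple random walk elsewhere,
and let $V_\alpha=P-P_\alpha$. This matrix annihilates constants, and its rows
vanish off $B$. The determinants below are indexed by $B$.

Given $\cF_D$, consider the chain on $D$ that steps to a uniform neighbour and
then follows the arrows until it is back in $D$. It is killed if it never
returns. Let $G_D$ be its Green function and let
$\Gamma_D(z,w)=G_D(z,w)+a(z-w)$.

\begin{lemma}\label{L:green}
Let $D\supseteq B_s$ with $s\ge8$. On $B_{s/2}\times B_{s/2}$, the kernel
$\Gamma_D$ is harmonic in each variable and
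$|\Gamma_D(z,w)-\Gamma_D(0,w)|\le C$. For $B\subseteq B_{s/4}$ we have
\begin{equation}\label{eq:det}
\PP(\alpha\mid\cF_D)=4^{-|B|}\det(I-V_\alpha a+V_\alpha\Gamma_D)
\quad\text{and}\quad
\PP(\alpha)=4^{-|B|}\det(I-V_\alpha a).
\end{equation}
\end{lemma}

\begin{proof}
The transitions into and out of $B_{s-1}$ are those of $P$, which gives
harmonicity. Fix $w\in B_{s/2}$ and write $G_D(\cdot,w)=G_0(\cdot,w)+H$ on
$B_s$. Here $G_0$ is the Green function killed on $\partial B_s$, and $H$ is
harmonic. On $B_{s/2}$ we have $G_0(z,w)+a(z-w)=\frac2\pi\log s+O(1)$, so it
suffices to bound the oscillation of $H$.

Let $m$ be the maximum of $G_D(\cdot,w)$ on $\partial B_{3s/4}$. The chain must
cross this set to get from $\partial B_s$ to $w$, so $H\le m$ on $B_s$. At the
maximizing point $H\ge m-C$. The Harnack inequality gives $0\le m-H\le C$ on
$B_{s/2}$.

By the matrix-tree theorem,
$\PP(\alpha\mid\cF_D)=4^{-|B|}\det(I+V_\alpha G_D)$, which is the first
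identity. The second follows on letting $s\to\infty$, since the entries of
$V_\alpha\Gamma_D$ are $O(1/s)$.
\end{proof}

When $B=B_\rho$ and $\PP(\alpha)>0$ we define
\[
T_\alpha=(I-V_\alpha a)^{-1}V_\alpha,\qquad\text{so that}\qquad
\PP(\alpha\mid\cF_D)=\PP(\alpha)\det(I+T_\alpha\Gamma_D).
\]
Note that $T_\alpha$ annihilates constants. The point of the next estimate is
that it is uniform in $\alpha$ and $\rho$.

\begin{lemma}\label{L:T}
If $\chi$ and $\psi$ are harmonic on $B_{4\rho}$ and bounded there by $1$ in
absolute value, then $|\langle\chi,T_\alpha\psi\rangle|\le C$.
\end{lemma}

\begin{proof}
Let $t=T_\alpha\psi$, which is supported on $B_\rho$, and let $\varphi=at$. Then
$(I-P)\varphi=-t$ and $t=V_\alpha(\psi+\varphi)$. Hence $\psi+\varphi$ is
$P_\alpha$-harmonic on $B_{3\rho}$. Changing the sign of $\psi$ if necessary, we
may assume that $\sum t\ge0$, so that $\varphi$ is bounded below. By recurrence,
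$\varphi\ge m:=\min_{B_\rho}\varphi$ everywhere.

Since $\alpha$ has no cycles, the chain $P_\alpha$ started in $B_\rho$ reaches
$\partial B_{2\rho}$ almost surely. The minimum principle for $\psi+\varphi$
therefore gives $\min_{\partial B_{2\rho}}\varphi\le m+2$. By the Harnack
inequality, $0\le\varphi-m\le C$ on $B_{3\rho+1}\setminus B_{2\rho-1}$.

Let $\zeta$ be a smooth cutoff equal to $1$ on $B_{2\rho}$ and to $0$ off
$B_{3\rho}$. The function $(I-P)(\zeta\chi)$ is supported on the same annulus
and is $O(\rho^{-2})$. The claim follows from
\[
\langle\chi,t\rangle=-\langle(I-P)(\zeta\chi),\varphi-m\rangle.\qedhere
\]
\end{proof}

For a kernel $\Gamma$ let
$\cD\Gamma(y)=\sum_i\nabla_{z_i}\nabla_{w_i}\Gamma(z,w)|_{z=w=y}$. For a
symmetric observable $X$ let
\[
b(X)=\E\bigl[X\,\langle z_1,T_\alpha z_1\rangle\bigr],
\]
where $z_1$ is the first coordinate function and $\alpha$ is the configuration
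in $B_\rho$. Lemma~\ref{L:T} gives $|b(X)|\lesssim[X]$.

\begin{lemma}\label{L:expand}
Let $\Gamma$ be harmonic in each variable on $B_s\times B_s$, with
$|\Gamma(z,w)-\Gamma(0,w)|\le\delta\lesssim1$. If $\eps=\rho/s$ is smaller than
an absolute constant, then
\[
\Tr(T_\alpha\Gamma)=O(\delta\eps)\qquad\text{and}\qquad
\det(I+T_\alpha\Gamma)=1+\Tr(T_\alpha\Gamma)+O(\delta^2\eps^3).
\]
Moreover, every symmetric observable $X$ of radius $\rho$ satisfies
\[
\E[X\Tr(T_\alpha\Gamma)]=b(X)\,\cD\Gamma(0)+O(\delta\eps^3\,\E|X|).
\]
\end{lemma}

\begin{proof}
Suppose that $\Gamma_1,\dots,\Gamma_k$ are harmonic in each variable on
$B_{5\rho}$. Represent them in both variables by the Poisson kernel of that box.
There are $O(\rho)$ boundary points, and the Poisson kernel is $O(1/\rho)$ on
$B_{4\rho}$. Lemma~\ref{L:T} thus yields
\begin{equation}\label{eq:traces}
|\Tr(T_\alpha\Gamma_1\cdots T_\alpha\Gamma_k)|
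\le C^k\prod_{l=1}^k\max_{B_{5\rho}\times B_{5\rho}}|\Gamma_l|.
\end{equation}
We may subtract $\Gamma(0,w)$ from $\Gamma(z,w)$, since $T_\alpha$ annihilates
constants. On $B_{5\rho}\times B_{5\rho}$ the discrete Taylor expansion then
reads
\[
\Gamma(z,w)=\ell(z)+q(z)+\sum_{i,j}M_{ij}z_iw_j+O(\delta\eps^3).
\]
Here $\ell$ is linear, $q$ is a combination of $z_1z_2$ and $z_1^2-z_2^2$, and
$M_{11}+M_{22}=\cD\Gamma(0)$. The first term is $O(\delta\eps)$ and the next two
are $O(\delta\eps^2)$. All the terms, including the remainder, are harmonic in
each variable. Expanding the determinant in traces and using \eqref{eq:traces}
gives
\[
\det(I+T_\alpha\Gamma)=1+\Tr(T_\alpha\Gamma)
+\tfrac12\bigl((\Tr T_\alpha\Gamma)^2-\Tr((T_\alpha\Gamma)^2)\bigr)
+O(\delta^3\eps^3).
\]
The quadratic term vanishes for the rank-one kernel $\ell(z)$, so it is
$O(\delta^2\eps^3)$.

Finally, the bilinear form
$(\chi,\psi)\mapsto\E[X\langle\chi,T_\alpha\psi\rangle]$ is invariant under the
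symmetries of the square. It therefore vanishes on $(1,\ell)$ and $(1,q)$, and
takes the value $b(X)\id(i=j)$ on $(z_j,z_i)$.
\end{proof}

\subsection{Amplitudes}

Define the \textbf{amplitude} $A(X)=\pm\frac4\pi b(X)$, and put
$m_D=\pm\frac\pi4\cD\Gamma_D$. The common sign is fixed in
Section~\ref{sec:burn}. Lemmas~\ref{L:green} and~\ref{L:expand}, together with
the difference estimates, give the following for a large absolute constant
$C_0$.

\begin{proposition}\label{P:one}
Let $X$ have radius $\rho$, and let $D\supseteq B_s(y)$ with $s\ge C_0\rho$.
Then
\begin{equation}\label{eq:mix}
\E[X(y)\mid\cF_D]=\E X+O\left(\frac\rho s\,\E|X|\right).
\end{equation}
If $X$ is symmetric, then $|A(X)|\lesssim[X]$ and
\begin{equation}\label{eq:one}
\E[X(y)\mid\cF_D]=\E X+A(X)m_D(y)+O([X]\rho s^{-3}).
\end{equation}
Moreover, $|m_D(y)|\lesssim s^{-2}$, and $|m_D(z)-m_D(y)|\lesssim|z-y|s^{-3}$
for $z\in B_{s/4}(y)$.
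\end{proposition}

\begin{proposition}\label{P:two}
Let $X,X'$ be symmetric observables of radii $\rho,\rho'\le r/(4C_0)$, where
$r=\|x\|_\infty$. Then
\[
\Cov(X(0),X'(x))=-\frac{A(X)A(X')}{2|x|^4}
+O\left([X][X']\frac{\rho+\rho'}{r^5}\right).
\]
\end{proposition}

\begin{proof}
Let $\alpha$ and $\beta$ be configurations on $B_\rho$ and $B_{\rho'}(x)$. Put
$a_z=a(\cdot-z)$, $\eps=\rho/r$ and $\eps'=\rho'/r$. Taking a Schur complement
in the second identity of \eqref{eq:det} gives
\[
\frac{\PP(\alpha,\beta)}{\PP(\alpha)\PP(\beta)}=\det(I+T_\alpha\Gamma_\beta),
\qquad \Gamma_\beta(z,w)=-\langle a_z-a_0,T_\beta a_w\rangle.
\]
The subtraction of $a_0$ is allowed because $T_\alpha$ annihilates constants.

For $z,w\in B_{r/4}$, the function $a_z-a_0$ is bounded on $B_{r/4}(x)$, and
$a_w$ has bounded oscillation there. Applying Lemma~\ref{L:expand} at $x$ gives
$\Gamma_\beta=O(\eps')$ and
\[
\overline\Gamma(z,w):=\E[X'(x)\Gamma_\beta(z,w)]
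=-b(X')\,\nabla(a_z-a_0)(x)\cdot\nabla a_w(x)+O(\eps'^3\,\E|X'|).
\]
Both terms on the right are harmonic in $z$ and $w$, and their sum is
$O(\eps'^2\,\E|X'|)$. We now apply Lemma~\ref{L:expand} at $0$, first to
$\Gamma_\beta$ and then to $\overline\Gamma$; its last assertion is linear in
the kernel. This gives
\[
\Cov(X(0),X'(x))=b(X)\,\cD\overline\Gamma(0)
+O(\eps^3\eps'^2\,\E|X|\,\E|X'|).
\]
The difference estimates show that
\[
\cD\overline\Gamma(0)=-b(X')\sum_{i,j}(\nabla_i\nabla_ja(x))^2
+O(r^{-2}\eps'^3\,\E|X'|),
\]
and the claim follows from \eqref{eq:hess}.
\end{proof}

By the transfer current theorem \cite{BP} and \eqref{eq:hess}, the covariance of
$\deg(0)$ and $\deg(x)$ has exact order $|x|^{-4}$. Hence $A(\deg)\neq0$.

\section{The geometry of the past}\label{sec:arms}

In this section we estimate how far one must look to determine $n(0)$, and how
likely a distant box is to affect it. We need these estimates up to constants,
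since a logarithmic loss would be as large as the main term.

\subsection{Three paths between two vertices}

Let $\Theta(z)$ be the probability that the ray of some neighbour of $0$ visits
$z$ and then $0$, while some neighbour of $z$ is outside the past of $0$. The
next proof uses planarity to fix the signs in a determinant, in the manner of
Fomin \cite{Fom}.

\begin{lemma}\label{L:theta}
$\Theta(z)\lesssim|z|^{-4}$.
\end{lemma}

\begin{proof}
We may take $|z|$ large. Since pasts are finite, it suffices to work in a wired
box whose size tends to infinity. On the event in question, delete $0$ and $z$
from the tree. Three distinct components are adjacent to both vertices: that of
the boundary, that of $p(z)$, and that of the given neighbour of $0$.

Choose a neighbour of $0$ in each of these components, using the child of $0$
for the component of $p(z)$. Let $w$ be the fourth neighbour and let $w'$ be next
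to $w$ in cyclic order. Join $0$ to $w'$, and also to $w$ if $w$ was a child of
$0$. Let $e_1,e_2$ be the two edges at $0$ other than $0w$ and $0w'$. Do the same
at $z$, using the child of $z$ for the third component, to obtain edges
$e_1',e_2'$.

Let $G'$ be the wired box with these four edges removed. We have produced a
three-component spanning forest of $G'$. Each component contains exactly one of
the three endpoints of $e_1,e_2$, and exactly one of the three endpoints of
$e_1',e_2'$. There are boundedly many choices of $G'$, and the map is
bounded-to-one.

Let $Y'(e,e')$ be the voltage across the endpoints of $e'$ when a unit current
flows in $G'$ between the endpoints of $e$. Let $\tau(G')$ be the number of
spanning trees of $G'$. By the all-minors matrix-tree theorem \cite{Cha},
$\tau(G')\det(Y'(e_i,e_j'))$ counts the above forests, each with the sign of its
matching between the two triples. Each triple lies on a face of the planar graph
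$G'$. The possible matchings therefore differ by $3$-cycles, and all have the
same sign.

On the four edges we have $Y'=Y(I-Y)^{-1}$, where $Y$ is the transfer current
matrix of the wired box. In the limit, the diagonal blocks of $I-Y$ are fixed
invertible matrices and the off-diagonal blocks are $O(|z|^{-2})$. Thus
$Y'(e_i,e_j')=O(|z|^{-2})$. The claim follows because $G'$ has fewer spanning
trees than the box.
\end{proof}

\subsection{Excursions and nets}

For $K\subseteq\Z^2$, an \textbf{excursion} from $z\in K$ is a walk started at
$z$ and stopped on its first return to $K$. The probability of an excursion is
unchanged by reversing it.

\begin{lemma}\label{L:exc}
For every $K$ and $s\ge1$,
\begin{equation}\label{eq:cap}
\sum_{z\in K\cap B_s}\mathbf P_z(\text{the excursion leaves }B_{2s})\le C.
\end{equation}
If $K$ is the disjoint union of $K_0$ and $K_1$, each containing a path across
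$B_{4s}\setminus B_{2s}$, then
\begin{equation}\label{eq:exc}
\sum_{z\in K_0}\mathbf P_z(\text{the excursion lies in $B_{8s}\setminus B_s$
and ends in $K_1$})\ge c.
\end{equation}
\end{lemma}

\begin{proof}
The first sum is at most the effective conductance from $B_s$ to the complement
of $B_{2s}$. For the second, start a walk at a uniform point of
$B_{4s}\setminus B_{2s}$ and kill it on leaving $B_{8s}\setminus B_s$. With
probability at least $c$ it makes two successive circuits of the smaller
annulus, and so contains an excursion from $K_0$ to $K_1$. Its expected number
of visits to any vertex is at most $C$.
\end{proof}

The next lemma is a quantitative form of Schramm's net argument \cite{Sch}.

\begin{lemma}\label{L:net}
\textup{(a)} Condition on the rays of a finite non-empty set of vertices. Let
$K$ be their union, let $K_1\subseteq K$ be determined by them, and let
$\omega(z)=\mathbf P_z(\text{the walk first meets $K$ in $K_1$})$. The
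conditional probability that the ray of some vertex of $B_s(y)$ first meets $K$
in $K_1$ is at most $C\max_{B_{2s}(y)}\omega$.

\textup{(b)} The probability that $0$ has two children whose pasts both leave
$B_R$ is $O(R^{-2})$.
\end{lemma}

\begin{proof}
For $k\ge1$ let $N_k$ be a grid of spacing $\lceil2^{-k}s\rceil$ in
$B_{s+s/k}(y)$, ending with the first grid of spacing $1$. Run Wilson's
algorithm from $N_1,N_2,\dots$ in turn. Each point of $N_{k-1}$ lies on an
infinite path that has been sampled before level $k$. Hence, for each fixed small
$c'>0$, a walk from a point of $N_k$ moves distance $c's/k^2$ without hitting the
tree of the earlier levels with probability at most $C\exp(-c2^k/k^2)$.

(a) We may assume that $K_1$ avoids $B_{2s}(y)$. The event then requires one of
the walks to make such a move and afterwards end in $K_1$. Its probability is at
most $C\sum_k4^k\exp(-c2^k/k^2)\max_{B_{2s}(y)}\omega$.

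(b) Take $y=0$ and $s=3R$, and let $\mathfrak T_k$ be the union of the rays from
$N_1,\dots,N_k$. Call $k\ge2$ bad if the ray of some point of $N_k$ moves
distance $R/(10k^2)$ before meeting $\mathfrak T_{k-1}$. Let $k^*$ be the last
bad level, or $1$ if there is none. Then $\E4^{k^*}\le C$.

The ray of every vertex of $B_{3R}$ meets $\mathfrak T_{k^*}$ before moving
distance $R/2$. Thus every vertex of $B_R$ at which the translated event occurs
is a branch point of $\mathfrak T_{k^*}$. There are at most $C4^{k^*}$ branch
points, and we conclude by translation invariance.
\end{proof}

\subsection{Long returns}

Let $\cE_\rho$ be the event that the ray of some neighbour of $0$ leaves $B_\rho$
before visiting $0$, and does visit $0$. Say that a neighbour $u$ of $v$
\textbf{separates} from $v$ if $\gamma_u$ and $\gamma_v$, each stopped just
before it leaves $B_\rho(v)$, are disjoint. Let $\cL_\rho$ be the event that some
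neighbour separates from $0$ and there is an oriented path in $B_\rho$ from
$\partial B_\rho$ to $0$. Then $\cE_\rho\subseteq\cL_\rho$, and $\cL_\rho$
depends only on the arrows in $B_\rho$.

\begin{lemma}\label{L:L}
$\PP(\cE_\rho)\le\PP(\cL_\rho)\lesssim\rho^{-2}$.
\end{lemma}

\begin{proof}
We may take $\rho$ large. Fix a neighbour $u$ of $0$, and condition on a ray
$K=\gamma_u$ that witnesses $\cE_\rho$. Apply \eqref{eq:exc} with $s=\rho/4$,
taking $K_0$ to be the part of the ray up to $0$. In expectation, at least $c$
vertices $z\in K_0\cap(B_{2\rho}\setminus B_{\rho/4})$ have a neighbour outside
the past of $0$. Hence
\[
\PP(\cE_\rho)\lesssim\sum_{z\in B_{2\rho}\setminus B_{\rho/4}}\Theta(z)
\lesssim\rho^{-2}.
\]

Next condition on $K=\gamma_0\cup\gamma_u$, and suppose that $u$ separates from
$0$ and is not in its past. The function $\omega$ associated with $K_1=\{0\}$ is
subharmonic away from $0$. Cover $\partial B_\rho$ by boxes of radius $\rho/4$.
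By Lemma~\ref{L:net}(a) and the mean value inequality, the past of $0$ meets
$\partial B_\rho$ with conditional probability at most
$C\rho^{-2}\sum_{z\in B_{2\rho}}\omega(z)$. Here $\omega(z)$ is the conditional
probability that $0\in\gamma_z$. Translating $z$ to the origin gives
\[
\PP(\cL_\rho\setminus\cE_\rho)\lesssim\rho^{-2}\,
\E\#\{(v,u):v\in\gamma_0\cap B_{2\rho},\ u\text{ separates from }v\}.
\]

It remains to bound this expectation. Condition on $K=\gamma_0$, and generate
$\gamma_u$ by an excursion from $v$ through $u$. If $u$ separates from $v$, there
are two possibilities. The first is that the excursion moves distance $\rho/4$.
This contributes $O(1)$ by \eqref{eq:cap} and a covering of $B_{2\rho}$ by
smaller boxes.

Otherwise the excursion ends at some $v'\in B_{3\rho}$ such that the arc of
$\gamma_0$ between $v$ and $v'$ has diameter at least $\rho/2$. By reversing
excursions, at the cost of a factor $2$, it suffices to count those with
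$v,v'\in B_{3\rho}$ and with $v'$ before $v$ on the ray. Each of these produces
the translate of $\cE_{\rho/5}$ at $v$. Their expected number is therefore
$O(\rho^2\PP(\cE_{\rho/5}))=O(1)$.
\end{proof}

\subsection{Pivotal boxes}

Let $\cI(s,R)$ be the event that there are two disjoint oriented paths in $B_R$
from $\partial B_R$ to $B_s$.

\begin{lemma}\label{L:I}
$\PP(\cI(s,R))\lesssim(s/R)^2$ for $1\le s\le R$.
\end{lemma}

\begin{proof}
We may assume that $R\ge100s$. Let $K$ be the union of the rays from
$\partial B_R$. For $z\in K$ let $S(z)=\{v\in\partial B_R:z\in\gamma_v\}$. Let
$\mathcal B$ be the event that some vertex of $B_{20s}$ has two children in $K$.
Lemma~\ref{L:net}(b) gives $\PP(\mathcal B)\lesssim(s/R)^2$.

Condition on the rays forming $K$, and suppose that
$\cI(s,R)\setminus\mathcal B$ holds. Then $S$ is constant along each oriented
path of $K$ in $B_{20s}$. It takes different values at the ends of the two
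disjoint paths: otherwise one end would lie on the path leading to the other. We
may therefore apply \eqref{eq:exc} with $K_0$ a level set of $S$.

Call a pair of neighbours $(z,u)$ \emph{useful} if $z\in K\cap B_{8s}$ and
$\gamma_u$ first meets $K$ at a vertex $z'\in B_{8s}$ with
$S(z')\not\subseteq S(z)$. By \eqref{eq:exc} and reversal of excursions, the
conditional expected number of useful pairs is at least $c$.

For a useful pair, $u$ is not in the past of $z$, so we may redirect $z$ to $u$.
In the new tree $z'$ has two children in $K$, so $\mathcal B$ holds. Moreover
$z$ is still in $K$, and the ray of its former parent leaves $B_{20s}$ before
meeting the new $K$. Given $K$, the expected number of pairs with these last two
properties is at most $C$, by \eqref{eq:cap}. Redirecting preserves the measure,
so $c\,\PP(\cI(s,R)\setminus\mathcal B)\le C\,\PP(\mathcal B)$.
\end{proof}

Let $\Piv(D)\in\cF_D$ be the event that two acyclic choices of the arrows in $D$
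give different values of $n(0)$.

\begin{proposition}\label{P:piv}
If $r=\|y\|_\infty$ and $1\le s\le r/4$, then
$\PP(\Piv(B_s(y)))\lesssim s^2r^{-4}$.
\end{proposition}

\begin{proof}
We may take $r$ large. Put $D=B_s(y)$, $t=s+1$ and $R=r/(10C_0)$. On $\Piv(D)$,
some neighbour $u$ of $0$ is in the past of $0$ for one choice of the arrows in
$D$ and not for another. The following then hold in the actual tree:
\begin{enumerate}
\item The ray $\gamma_u$ enters $D$ without first visiting $0$. The rays
$\gamma_u$ and $\gamma_0$, stopped just before entering $D$, are disjoint.
\item The set $B_t(y)\setminus D$ contains a vertex in the past of $0$ and a
vertex outside it.
\end{enumerate}
For the second statement, consider the last exit from $D$ of the path from $u$
to $0$ under the first choice, and of the ray from $u$ under the second. In
particular $\cL_R$ holds. By Lemma~\ref{L:L}, this proves the claim when
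$t\ge R/20$, so we assume that $t<R/20$.

If $\gamma_0$ meets $B_{10t}(y)$, then the translate of $\cI(10t+1,R)$ to $y$
also holds. By \eqref{eq:mix} and Lemmas~\ref{L:L} and~\ref{L:I}, this case has
probability $O(r^{-2}(s/r)^2)$.

For the remaining case, condition on $K=\gamma_0\cup\gamma_u$, and suppose that
$\gamma_u$ enters $D$ while $\gamma_0$ avoids $B_{10t}(y)$. Let
$K_1=\gamma_0\setminus\{0\}$ if $u$ is in the past of $0$, and let $K_1=\{0\}$
otherwise. Define $\omega$ as in Lemma~\ref{L:net} and put
$M=\max_{B_{2t}(y)}\omega$. The second statement above has conditional
probability at most $CM$.

In $B_{10t}(y)$, the function $\omega$ vanishes on $K$ and is harmonic off $K$.
If $M>0$, the maximum principle gives a path across
$B_{4t}(y)\setminus B_{2t}(y)$ on which $\omega\ge M$. Applying \eqref{eq:exc} to
this path and $K$ gives
\[
\sum_{z\in\gamma_u\cap B_{8t}(y)}\ \sum_{w\sim z}\omega(w)\ge cM.
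\]
The left side is the conditional expected number of such pairs $(z,w)$ for which
$\gamma_w$ first meets $K$ in $K_1$. If $u$ is in the past of $0$, such a pair
witnesses the event defining $\Theta(z)$. Otherwise that event holds after
redirecting $z$ to $w$. This case therefore has probability at most
$C\sum_{z\in B_{8t}(y)}\Theta(z)\lesssim s^2r^{-4}$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{From the sandpile to the tree}\label{sec:burn}

The two-point analogue of \eqref{eq:f} is not exact, but its error is small
enough.

\begin{lemma}\label{L:burn}
For $|x|>1$ we have $\sigma_{ij}(x)=\Cov(f_i(0),f_j(x))+O(|x|^{-4})$. There is
no error when $i=1$.
\end{lemma}

\begin{proof}
Work in a wired box and put $k=5-i$ and $l=5-j$. In Dhar's burning test
\cite{Dhar}, the boundary is lit, and a vertex of height $h$ burns once $5-h$ of
its edges lead to burnt vertices. A configuration is recurrent if and only if
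every vertex burns.

Consider the configurations off $\{0,x\}$ that burn when the boundary, $0$ and
$x$ are all lit. Light these three roots in a prescribed order, letting the fire
stop before lighting the next. The burning bijection \cite{MD92,JW} identifies
these configurations with the spanning forests having these three roots, the
components being the sets burnt in the three stages.

Given such a forest, let $r_0$ count the edges from $0$ to the boundary
component, and let $c_0$ count those to the component of $x$. Define $r_x,c_x$
symmetrically. If $0$ can burn without $x$, we use the order in which $0$
precedes $x$, and otherwise the opposite order. The number of recurrent
configurations with $h(0)=i$ and $h(x)=j$ is thus the sum over forests of
\[
\id(r_0\ge k,\ r_x+c_x\ge l)+\id(r_0<k\le r_0+c_0,\ r_x\ge l).
\]
Let $g_k(n)=\id(n\ge k)/n$, with $g_k(0)=0$. By choosing the parents of $0$ and
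$x$, we see that the sum of $f_i(0)f_j(x)$ over spanning trees is the sum over
forests of
\begin{multline*}
r_0r_x\,g_k(r_0+c_0)g_l(r_x+c_x)+r_0c_x\,g_k(r_0)g_l(r_x+c_x)\\
+c_0r_x\,g_k(r_0+c_0)g_l(r_x).
\end{multline*}
The two expressions agree whenever one of $r_0,c_0,r_x,c_x$ vanishes. If all
four are positive, attach $x$ to the component of $0$ and $0$ to the boundary
component. This gives a tree in the event defining $\Theta(x)$, so the first
claim follows from Lemma~\ref{L:theta}. In this case we also have
$r_0+c_0\le3$, since $c_x>0$. Both expressions then vanish when $k=4$, which
gives the second claim.
\end{proof}

Comparing \eqref{eq:11} with Proposition~\ref{P:two} shows that
$A(f_1)^2=P_1^2$. We fix the sign in the definition of the amplitude so that
$A(f_1)=P_1$.

\subsection{Replacing an observable by an average of degrees}

Fix $i\in\{2,3,4\}$ and a vertex $x$ with $r=\|x\|_\infty$ large. Let $R$ be the
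largest power of $2$ not exceeding $r/(100C_0)$. From now on $\rho$ ranges over
$4,8,\dots,R$.

Define $f_i^\rho(v)$ as in \eqref{eq:f}, except that a neighbour is counted in
the past of $v$ only if its ray reaches $v$ without leaving $B_\rho(v)$. Put
\[
X_{i,4}=f_i^4,\qquad X_{i,\rho}=f_i^\rho-f_i^{\rho/2}\quad(\rho\ge8),
\qquad F=f_i(0)-f_i^R(0).
\]
Each $X_{i,\rho}$ is a symmetric observable of radius $\rho$.
Lemma~\ref{L:L} gives
\begin{equation}\label{eq:sizes}
[X_{i,\rho}]\lesssim1,\qquad |F|\le\id(\cL_R),\qquad \E|F|\lesssim r^{-2}.
\end{equation}

Let $D=B_s(y)$ with $y\in B_{r/2}(x)$ and $1\le s\le r/8$. Off the event
$\Piv(D)$, the variable $F$ is determined by $\cF_D$. Thus, if $Z$ satisfies
$\E[Z\mid\cF_D]=0$ and $\E[|Z|\mid\cF_D]\le\lambda$, then
Proposition~\ref{P:piv} gives
\begin{equation}\label{eq:incr}
|\E[FZ]|\lesssim\lambda s^2r^{-4}.
\end{equation}

Choose a probability mass function $\kappa_\rho$ supported on $B_\rho$ whose
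differences across edges are $O(\rho^{-3})$, and define
\[
\Phi_\rho(y)=\frac1{A(\deg)}\sum_z\kappa_\rho(z-y)\,(\deg(z)-2).
\]
Every edge of the tree is the arrow at exactly one of its endpoints, so
\begin{equation}\label{eq:div}
\Phi_\rho(y)=\sum_zJ_z,\qquad\text{where}\quad
J_z=\frac{\kappa_\rho(p(z)-y)-\kappa_\rho(z-y)}{A(\deg)}=O(\rho^{-3}).
\end{equation}
This summation by parts gains a factor of $\rho$, and is the reason for using
the degree.

\begin{proposition}\label{P:replace}
Let $y\in B_R(x)$ and let $X$ be a symmetric observable of radius $\rho$. Then
\[
\Cov(F,X(y))=A(X)\Cov(F,\Phi_\rho(y))+O([X]r^{-4}).
\]
Moreover, $\Cov(F,\Phi_R(y))=O(r^{-4})$.
\end{proposition}

\begin{proof}
Let $s_k=2^{k+2}C_0\rho$ and $D_k=B_{s_k}(y)$ for $0\le k\le N$, where $N$ is
maximal with $s_N\le r/8$. Write $\E_k=\E[\,\cdot\mid\cF_{D_k}]$, and drop $y$
from the notation.

We first treat the scales below $s_0$. By \eqref{eq:mix} we have
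$\E_0|X|\lesssim\E|X|$, so \eqref{eq:incr} gives
\begin{equation}\label{eq:nearX}
|\E[F(X-\E_0X)]|\lesssim[X]r^{-4}.
\end{equation}
For $z\in B_{\rho+1}(y)$, decompose $J_z-\E_0J_z$ into martingale differences.
We use the boxes $B_1(z),B_2(z),B_4(z),\dots$ of radius at most $s_0/2$,
followed by $D_0$. By \eqref{eq:mix}, the difference at radius $s$ is
$O(\rho^{-3}/s)$. By \eqref{eq:incr} it contributes $O(\rho^{-3}sr^{-4})$.
Summing over $s$ and over the $O(\rho^2)$ non-zero terms of \eqref{eq:div}
gives
\begin{equation}\label{eq:nearPhi}
|\E[F(\Phi_\rho-\E_0\Phi_\rho)]|\lesssim r^{-4}.
\end{equation}

We now treat the larger scales. Apply \eqref{eq:one} to each $\deg(z)$, and use
the Lipschitz bound on $m_{D_k}$, to obtain
\begin{equation}\label{eq:farPhi}
\E_k\Phi_\rho=\E\Phi_\rho+m_{D_k}(y)+O(\rho s_k^{-3}).
\end{equation}
Let $Z$ be $X-A(X)\Phi_\rho$ minus its mean. The terms involving $m_{D_k}(y)$ in
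\eqref{eq:one} and \eqref{eq:farPhi} cancel, so
$|\E_kZ|\lesssim[X]\rho s_k^{-3}$. Apply \eqref{eq:incr} to each
$\E_{k-1}Z-\E_kZ$, and \eqref{eq:sizes} to the last term $\E_NZ$. This gives
\[
|\E[F\,\E_0Z]|\lesssim[X]\sum_{k=1}^N\frac\rho{s_k}\,r^{-4}+[X]\rho r^{-5}
\lesssim[X]r^{-4}.
\]
Together with \eqref{eq:nearX} and \eqref{eq:nearPhi}, this proves the first
claim.

When $\rho=R$, the estimate \eqref{eq:farPhi} gives
$|\E_0\Phi_R-\E\Phi_R|\lesssim r^{-2}$. The second claim then follows from
\eqref{eq:sizes} and \eqref{eq:nearPhi}.
\end{proof}

Let $S_i=\sum_\rho A(X_{i,\rho})$ be the total amplitude of $f_i^R$. The next
lemma is the only place where we use \eqref{eq:1j}.

\begin{lemma}\label{L:calibrate}
We have $S_i=A_i\log r+O(1)$. Moreover, $\Cov(F,\Phi_\rho(x))=O(r^{-4})$
uniformly in $\rho\le R$.
\end{lemma}

\begin{proof}
Put $\Delta=A_i\log r-S_i$ and let $y\in B_R(x)$. By Lemma~\ref{L:burn} and
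\eqref{eq:1j},
\[
\Cov(f_i(0),f_1(y))=-\frac{P_1A_i\log r}{2|y|^4}+O(r^{-4}).
\]
Summing Proposition~\ref{P:two} over $\rho$ gives
\[
\Cov(f_i^R(0),f_1(y))=-\frac{P_1S_i}{2|y|^4}+O(r^{-4}).
\]
Hence $\Cov(F,f_1(y))=-P_1\Delta/(2|y|^4)+O(r^{-4})$. Applying
Proposition~\ref{P:replace} with radius $4$ to both $f_1$ and $\deg$, we deduce
that
\[
\frac{\Cov(F,\deg(y))}{A(\deg)}=-\frac\Delta{2|y|^4}+O(r^{-4}).
\]
Averaging over $y$ gives, for every $\rho\le R$,
\[
\Cov(F,\Phi_\rho(x))=-\frac\Delta2\sum_y\frac{\kappa_\rho(y-x)}{|y|^4}
+O(r^{-4}).
\]
The sum has exact order $r^{-4}$. For $\rho=R$ the left side is $O(r^{-4})$ by
Proposition~\ref{P:replace}, so $\Delta=O(1)$. Both claims follow.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Lemma~\ref{L:burn}, it suffices to treat $\Cov(f_i(0),f_j(x))$. With
$F'=f_j(x)-f_j^R(x)$, this covariance equals
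\[
\Cov(f_i^R(0),f_j^R(x))+\Cov(F,f_j^R(x))+\Cov(f_i^R(0),F')+\Cov(F,F').
\]
By Proposition~\ref{P:two}, \eqref{eq:sizes} and Lemma~\ref{L:calibrate}, the
first term is
\[
-\frac{S_iS_j}{2|x|^4}+O\Bigl(\sum_{\rho,\rho'}\frac{\rho+\rho'}{r^5}\Bigr)
=-\frac{A_iA_j\log^2r}{2|x|^4}+O\left(\frac{\log r}{r^4}\right).
\]
By Proposition~\ref{P:replace} and Lemma~\ref{L:calibrate}, the second term is
\[
\sum_\rho\Bigl(A(X_{j,\rho})\Cov(F,\Phi_\rho(x))+O(r^{-4})\Bigr)
=O\left(\frac{\log r}{r^4}\right).
\]
The third term obeys the same bound, by exchanging the two sites. Finally, $|F|$
and $|F'|$ are bounded by the indicators of $\cL_R$ and of its translate to $x$.
By \eqref{eq:mix} and Lemma~\ref{L:L}, the fourth term is
$O(\PP(\cL_R)^2)=O(r^{-4})$. Since $\log r=\log|x|+O(1)$, the theorem follows.
\end{proof}

\begin{remark}
The upper bound $|\sigma_{ij}(x)|\lesssim|x|^{-4}\log^2|x|$ does not depend on
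\eqref{eq:1j}. Indeed, \eqref{eq:sizes} gives $|S_i|\lesssim\log r$. The
martingale argument of Proposition~\ref{P:replace}, applied to $\Phi_\rho$
alone, gives $\Cov(F,\Phi_\rho(x))=O(r^{-4}\log r)$. These two bounds can be
used in place of Lemma~\ref{L:calibrate} in the proof above.
\end{remark}

\end{document}
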